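\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{rmq}[prop]{Remark}

\DeclareMathOperator{\br}{Br}
\DeclareMathOperator{\ind}{ind}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}

\begin{document}
\title{Zero-cycles on projective homogeneous varieties over a $p$-adic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\em R\'esum\'e} : Sur un corps $p$-adique, deux z\'ero-cycles de m\^eme degr\'e sur un espace homog\`ene projectif d'un groupe lin\'eaire connexe sont rationnellement \'equivalents. Aucune hypoth\`ese n'est faite sur le groupe, ni sur $p$. Sur un corps de nombres, j'obtiens le m\^eme \'enonc\'e pour les produits de vari\'et\'es de Severi--Brauer.

\smallskip

{\em Summary} : Over a $p$-adic field, two zero-cycles of the same degree on a projective homogeneous space of a connected linear group are rationally equivalent. No assumption is made on the group or on $p$. Over a number field, I obtain the same statement for products of Severi--Brauer varieties.

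\bigskip

{\em Keywords} : zero-cycles, projective homogeneous varieties, local fields, Brauer group, index of a curve

MSC 2020. Primary : 14C25, 14M17, 14G20. Secondary : 16K50, 11S15, 20G25.

\section{Introduction}

Let $k$ be a field of characteristic zero and $X$ a projective $k$-variety which is homogeneous under a connected linear algebraic group. Let $A_0(X)$ be the kernel of the degree map $CH_0(X)\to\Z$. It is the torsion subgroup of $CH_0(X)$, and it vanishes if $X$ has a rational point. Does it vanish when $X$ has none?

The answer is yes for Severi--Brauer varieties (Panin \cite{Panin}) and for quadrics (Swan \cite{Swan}, and independently Karpenko). Krashen \cite{Krashen} and Chernousov and Merkurjev \cite{CM} have dealt with many other cases, one type of group at a time, under restrictions on the parabolic subgroup or on the Tits algebras. For the flag varieties of a single central simple algebra I refer to the recent preprint of C-Ramachandran and Hogadi \cite{CRH}, and I claim no priority in that case. Over an arbitrary field the answer is no: there are counterexamples, due to Vishik and to Karpenko (see the introductions of \cite{CM} and \cite{Krashen}).

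Here I settle the question over $p$-adic fields, that is, finite extensions of $\Q_p$. Over such a field $A_0(X)=0$ for every projective homogeneous variety $X$. The group need not be simple, it may split only over a wildly ramified extension, and the $p$-primary torsion is included. Over number fields I do not reach the general case. I prove that $A_0(X)=0$ when $X$ is a product of Severi--Brauer varieties, with any number of factors and of any indices.

Section 2 describes the fields over which $X$ has a point. Section 3 reduces the problem to comparing closed points of minimal degree. This way of proceeding is that of \cite{CM} and \cite{Krashen}. The new ingredient is in Section 4, where such points are joined by curves $g(x)=ct^m$ with $m$ very large. The maps from these curves to $X$ are never written down. Their existence follows from a theorem of Roquette and Lichtenbaum, once one has checked that certain curves have no points of small degree. The two theorems are proved in Section 5.

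\section{The varieties}

Let $X$ be as above. The radical and the centre of the group act trivially on $X$, so I may assume that the group $G$ is semisimple and adjoint.

A field $E\supset k$ is a {\em splitting field} of $X$ if $X(E)\neq\emptyset$. In that case $X_E=G_E/P$, and $X_E$ contains the unipotent radical of a parabolic subgroup opposite to $P$ as an open set \cite{BT}. Thus $X_E$ is $E$-rational. In particular $X(E)$ is Zariski dense, and $A_0(X_E)=0$ by birational invariance \cite[Prop.~6.3]{CTC}. By restriction and corestriction, $A_0(X)$ is a torsion group.

\begin{prop}\label{data}
Let $k$ be a $p$-adic field. There is a finite family of triples $(K_j,D_j,r_j)$, where $K_j/k$ is a finite extension, $D_j$ is a central division algebra over $K_j$ and $r_j$ divides $\ind D_j$, with the following property. An arbitrary field $E\supset k$ splits $X$ if and only if
$$\ind(D_j\otimes_{K_j}E') \ \text{ divides } \ r_j$$
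for every $j$ and every field factor $E'$ of $E\otimes_kK_j$.
\end{prop}

\begin{proof}
This is the usual passage to the anisotropic kernel. Let $S\subset G$ be a maximal split torus, $H$ its centralizer, and $\lambda$ a cocharacter of $S$ with centralizer $H$. The parabolic subgroup attached to $\lambda$ has a unique open orbit $\Omega$ in $X$, which is therefore defined over $k$. The morphism $x\mapsto\lim_{s\to0}\lambda(s)x$ maps $\Omega$ onto a closed $H$-orbit $X_0\subset X$. A splitting field of $X_0$ splits $X$. Conversely, if $X(E)\ne\emptyset$, then $\Omega(E)\neq\emptyset$ by density, hence $X_0(E)\neq\emptyset$.

The variety $X_0$ is projective and homogeneous under the adjoint group of $H$, which is anisotropic. By Kneser's theorem (\cite{Kneser}, \cite[Thm.~6.5]{PR}), an anisotropic adjoint group over a $p$-adic field is a product of groups $R_{K_j/k}PGL_1(D_j)$. Hence $X_0=\prod_jR_{K_j/k}Y_j$, where $Y_j$ is a variety of flags of right ideals of $D_j$ of given reduced dimensions. Such a flag exists over a field $E'$ if and only if $\ind(D_j\otimes E')$ divides all these dimensions. Take for $r_j$ the greatest common divisor of these dimensions and of $\ind D_j$.
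\end{proof}

Because of the fields $K_j$, the degree of a finite extension of $k$ does not determine whether it splits $X$. For instance, let $K/k$ be biquadratic and let $X$ be the Weil restriction of the $K$-conic without points. Every quartic extension of $k$ splits $X$, except $K$.

\section{Their splitting fields}

In the first part of this section, $k$ is any field of characteristic zero.

Let $L$ be a splitting field of $X$, finite over $k$. Since $A_0(X_L)=0$, all $L$-points of $X$ have the same direct image in $CH_0(X)$. I denote it by $[L]$ and call it the {\em class} of $L$. These classes generate $CH_0(X)$, and $[L']=[L':L]\,[L]$ for every finite extension $L'/L$. The same notation will be used over extensions of $k$.

Fix a prime $\ell$, and let $F$ be the fixed field of a pro-$\ell$-Sylow subgroup of the absolute Galois group of $k$. The $\ell$-primary part of $A_0(X)$ injects into $A_0(X_F)$. The field $F$ contains $\mu_\ell$. Its finite extensions have $\ell$-power degree, and each nontrivial one contains a cyclic extension of degree $\ell$. A finite extension $F'$ of $F$ is a field of the same kind, relative to some finite extension of $k$.

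For such an $F'$, let $\iota(F')$ be the least degree over $F'$ of a splitting field of $X_{F'}$. The splitting fields of that degree are called {\em minimal}. I say that two minimal splitting fields are {\em linked} if they have the same class in $CH_0(X_{F'})$, or if they contain isomorphic extensions of $F'$ of degree $\ell$.

\begin{prop}\label{formal}
Assume that, over every finite extension $F'$ of $F$, any two minimal splitting fields are joined by a chain of minimal splitting fields, each linked to the next. Then $A_0(X_{F'})=0$ for every such $F'$.
\end{prop}

\begin{proof}
I argue by induction on $n=\iota(F')$. The case $n=1$ is known. Let $n>1$, and assume the result for all smaller values.

Suppose $\iota(F')=n$, and let two minimal splitting fields contain the same extension $F_1/F'$ of degree $\ell$. Then $\iota(F_1)=n/\ell$. So the two fields have the same class in $CH_0(X_{F_1})$, hence in $CH_0(X_{F'})$. It follows that, whenever $\iota(F')\le n$, all minimal splitting fields over $F'$ have the same class $z(F')$.

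It remains to see that, for all $F'$ with $\iota(F')\le n$, the class of every splitting field $L$ is a multiple of $z(F')$. I use a second induction, on $[L:F']$. There is nothing to prove if $L=F'$. Otherwise, let $F_1\subset L$ have degree $\ell$ over $F'$. Then $\iota(F_1)$ is $\iota(F')/\ell$ or $\iota(F')$, and the class of $L$ in $CH_0(X_{F_1})$ is a multiple of $z(F_1)$. In the first case the direct image of $z(F_1)$ is $z(F')$. In the second case, let $L_0$ be a minimal splitting field over $F'$. Then $L_0\otimes_{F'}F_1$ is a field, it is a minimal splitting field over $F_1$, and so the direct image of $z(F_1)$ is $\ell\,z(F')$.
\end{proof}

From here to the end of Section 4, the field $k$ is $p$-adic.

The field $F$ is henselian, with infinite residue field. I normalize its valuation $v$ so that $v(F^*)=\Z_{(\ell)}$, extend it to an algebraic closure, and fix $\pi\in F$ with $v(\pi)=1$. A finite extension $K/F$ is a union of extensions of degree prime to $\ell$ of a $p$-adic field. It follows that $[K:F]=ef$, where $f$ is the residue degree and $v(K^*)=\frac1e\Z_{(\ell)}$. It also follows that, for a central simple $K$-algebra $D$ and a finite extension $K'/K$,
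\begin{equation}\label{index}
\ind(D\otimes_KK')=\frac{\ind D}{\gcd(\ind D,[K':K])}.
\end{equation}

Replace each $K_j$ by the field factors of $K_j\otimes_kF$, each $D_j$ by the corresponding division algebras, and each $r_j$ by its greatest common divisor with their index. This gives triples over $F$, still denoted $(K_j,D_j,r_j)$, for which Proposition \ref{data} holds. Put $d_j=(\ind D_j)/r_j$, and discard the triples with $d_j=1$, which impose no condition. By (\ref{index}):

\medskip
\noindent $(*)$ \ {\em A finite extension $L/F$ splits $X$ if and only if, for every $j$, every field factor of $L\otimes_FK_j$ has degree over $K_j$ divisible by $d_j$.}

\section{Curves joining two splitting fields}

The theorem of Roquette and Lichtenbaum (\cite[Thm.~1]{Roquette}, \cite[Thm.~3]{Licht}) reads as follows. If $C$ is a smooth, projective, geometrically connected curve over a $p$-adic field $K_0$, then the kernel of $\br K_0\to\br K_0(C)$ is cyclic, and its order is the greatest common divisor of the degrees of the closed points of $C$. I shall use it in the following form.

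\begin{lem}\label{RL}
Let $K/F$ be finite, $D$ a central simple $K$-algebra and $U$ a smooth integral $K$-curve. If $\ind D$ divides the degree over $K$ of every closed point of $U$, then $K(U)$ splits $D$.
\end{lem}

\begin{proof}
By (\ref{index}), I may replace $K$ by its algebraic closure in $K(U)$, and so assume $U$ geometrically integral. Descend $U$ and $D$ to $U_0$ and $D_0$ over a $p$-adic subfield $K_0\subset K$, large enough that $\ind D_0=\ind D$. A closed point of $U_0$ becomes over $K$ a sum of closed points of $U$, so its degree is divisible by $\ind D_0$. Every divisor on the smooth completion of $U_0$ is linearly equivalent to one supported in $U_0$. The theorem now applies.
\end{proof}

Let $g\in F[x]$ be monic and irreducible of degree $n$, let $c\in F^*$ be such that $y^n-c$ is irreducible, and let $m$ be a multiple of $n$. Let $C$ be the smooth projective model of the curve
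\begin{equation}\label{curve}
g(x)=c\,t^m.
\end{equation}
It is geometrically integral, since $g$ has simple roots. Put $y=x/t^{m/n}$. The map $t:C\to{\mathbb P}^1$ is \'etale over $0$ and $\infty$, and the fibres there are the spectra of
$$L=F[x]/(g)\qquad\text{and}\qquad L'=F[y]/(y^n-c).$$
Suppose that
\begin{equation}\label{goal}
\ind\bigl(D_j\otimes_{K_j}K_j(C)\bigr)\ \text{ divides }\ r_j\quad\text{for every } j.
\end{equation}
Then Proposition \ref{data} gives a morphism $C\to X_F$. The direct image of the divisor of $t$ yields $[L]=[L']$.

\begin{prop}\label{tame}
Assume $\ell\neq p$. Let $L$ and $L'$ be splitting fields of the same degree $n>1$ over $F$, with $L'/F$ totally ramified. Then $[L]=[L']$.
\end{prop}

\begin{proof}
{\em Choice of the curve.} Let $L_0$ be the maximal unramified subextension of $L/F$, and $e=[L:L_0]$. Since the ramification is tame, $L=L_0(\theta)$ with $\theta^e=\pi u$, where $u$ is a unit of $L_0$.

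I may assume that the class of $u$ generates the residue field $\kappa$ of $L_0$ over that of $F$. Indeed, if this residue extension is nontrivial, it has a unique maximal proper subextension $\kappa'$. The group $\kappa^*/\kappa'^*$ is infinite and locally cyclic, so it is not killed by $e$. Hence, after multiplying $\theta$ by a suitable unit of $L_0$, the class of $u$ lies outside $\kappa'$.

Let $\sigma,\sigma'$ be two $F$-embeddings of $L$ with $v(\sigma\theta/\sigma'\theta-1)>0$. Then $\sigma u$ and $\sigma'u$ have the same residue, so $\sigma=\sigma'$ on $L_0$. Thus $\sigma\theta/\sigma'\theta$ is an $e$-th root of unity congruent to $1$, and $\sigma=\sigma'$. Therefore $L=F(\theta)$, and the roots $\theta_i$ of the minimal polynomial $g$ of $\theta$ satisfy
\begin{equation}\label{roots}
v(\theta_i)=v(\theta),\qquad v(\theta_i-\theta_{i'})=v(\theta)\quad (i\neq i').
\end{equation}

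Likewise $L'=F(\theta')$ with $\theta'^n=c\in F$, and after dividing $\theta'$ by $\pi$ I may assume $v(c)=1-n$. For $m$ a power of $\ell$ divisible by $n$, put
$$\rho=\frac{n\,v(\theta)-v(c)}{m}.$$
The numerator is not zero. I may therefore choose $m$ so large that, for every $j$, the order of $\rho$ in $\Q/v(K_j^*)\simeq\Q_\ell/\Z_\ell$ is divisible by $n\ind D_j$.

I shall prove (\ref{goal}) for the curve (\ref{curve}). Fix $j$ and drop it from the notation, so that $\ind D=dr$.

\medskip

{\em Points of the curve.} Let $E/K$ be finite, and let $x,t\in E^*$ satisfy (\ref{curve}). Put $h=v(t)-\rho$, so that $v(g(x))=n\,v(\theta)+mh$.

If $h>0$, then $v(x-\theta_i)>v(\theta)$ for some $i$. By (\ref{roots}) and Krasner's lemma,
\begin{equation}\label{plus}
\theta_i\in E,\qquad v(x)=v(\theta),\qquad v(y)=v(\theta')-\tfrac mn h .
\end{equation}

If $h<0$, then $v(x)<v(\theta)$. So $g(x)/x^n$ is a unit congruent to $1$, hence an $n$-th power in $E$. Thus $c$ is an $n$-th power in $E$, and for some conjugate $\theta'_i$ of $\theta'$,
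\begin{equation}\label{minus}
\theta'_i\in E,\qquad v(x)=v(\theta)+\tfrac mn h,\qquad v(y)=v(\theta') .
\end{equation}

By $(*)$, the degrees of $K(\theta_i)$ and $K(\theta_i')$ over $K$ are divisible by $d$. To pass from $d$ to $dr$, I need a covering of degree $r$.

\medskip

{\em An auxiliary function.} In the maximal unramified extension of $K$ all units are $n$-th powers. Hence the value group of $K(\theta_i)$ is the larger of $v(K^*)$ and $\Z_{(\ell)}v(\theta)$, whatever $i$ is. If it is $v(K^*)$, let $\varphi_0$ be an element of $K^*$ whose valuation $\gamma_0$ generates this $\Z_{(\ell)}$-module. Otherwise let $\varphi_0=x$ and $\gamma_0=v(\theta)$. In both cases $\gamma_0$ generates the value group of $K(\theta_i)$.

Define $\varphi_\infty$ and $\gamma_\infty$ in the same way, with $\theta'$ and $y$ in place of $\theta$ and $x$. Then $\gamma_\infty$ generates the value group of $K(\theta_i')$.

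Both $\gamma_0$ and $\gamma_\infty$ lie in $\frac1nv(K^*)$. By the choice of $m$, there are $\mu\in K^*$ and an integer $q>m/n$ such that
$$r\,(v(\mu)+q\rho)=\gamma_0-\gamma_\infty.$$
Define
$$\varphi=\varphi_0+(\mu t^q)^r\varphi_\infty\in K(C).$$
At a point as above, the second term has valuation $\gamma_0-\gamma_\infty+qrh+v(\varphi_\infty)$.

If $h>0$, then by (\ref{plus}) the first term has valuation $\gamma_0$, and the second has valuation at least $\gamma_0+(qr-m/n)h>\gamma_0$. If $h<0$, then by (\ref{minus}) the second term has valuation $\gamma_0+qrh$, and the first has valuation at least $\gamma_0+(m/n)h>\gamma_0+qrh$. Thus
\begin{equation}\label{phi}
v(\varphi)=\gamma_0\quad\text{if } h>0,\qquad
v(\varphi)=\gamma_\infty+r\,v(\mu t^q)\quad\text{if } h<0.
\end{equation}
In particular $\varphi\ne0$.

\medskip

{\em The covering.} Each field factor of $K(C)[w]/(w^r-\varphi)$ is the function field of a smooth integral $K$-curve $U$ on which $x$, $t$ and $w$ are invertible. Let $E$ be the residue field of a closed point of $U$. I claim that $dr$ divides $[E:K]$.

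If $h=0$, then $\rho\in v(E^*)$, and the claim follows from the choice of $m$. If $h>0$, then (\ref{phi}) gives $\gamma_0\in r\,v(E^*)$. So $r$ divides the ramification index of $E/K(\theta_i)$, while $d$ divides $[K(\theta_i):K]$. If $h<0$, then (\ref{phi}) gives $\gamma_\infty\in r\,v(E^*)$, and the same argument applies to $K(\theta'_i)$.

By Lemma \ref{RL}, every field factor splits $D$. Their degrees over $K(C)$ add up to $r$. Hence $\ind(D\otimes K(C))$ divides $r$, which is (\ref{goal}).
\end{proof}

For $\ell=p$, valuations alone no longer exclude the unwanted points. Two lemmas are needed. Put $B=p\,v(p)/(p-1)$. Since $\mu_p\subset F$, this number lies in $p\Z_{(p)}$.

\begin{lem}\label{units}
Assume $\ell=p$, and let $M/F$ be finite. Let $\delta\in M$ with $v(\delta)>0$.

{\rm (i)} If $v(\delta)>B$, then $1+\delta\in M^{*p}$.

{\rm (ii)} Consider the elements $1+\delta$ with $v(\delta)<B$ and $v(\delta)\notin p\,v(M^*)$. Two of them with different values of $v(\delta)$ have different classes in $M^*/M^{*p}$. In particular the units of $M$ have infinite image in $M^*/M^{*p}$.
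\end{lem}

\begin{proof}
Statement (i) is Hensel's lemma. For (ii), the quotient of two such elements is again of this form, so it is enough to see that none is a $p$-th power. A $p$-th root would be of the form $1+z$ with $v(z)>0$. But the valuation of $(1+z)^p-1$ is $p\,v(z)$ if $v(z)<B/p$, and it is at least $B$ otherwise. The last assertion holds because $v(M^*)\setminus p\,v(M^*)$ is dense in $\mathbb R$.
\end{proof}

\begin{lem}\label{powers}
Assume $\ell=p$. Let $M/F$ be finite, with maximal unramified subextension $M_0$, and let $m'$ be a power of $p$. If $m$ is a large enough power of $p$, then for every $t\in M^*$ one can write
$$t^m=s^{m'}(1+\eta),\qquad s\in M_0^*,\quad \eta\in M,\quad v(\eta)>B.$$
\end{lem}

\begin{proof}
Let $e=[M:M_0]$, and let $\varpi\in M$ have valuation $1/e$. There is $\lambda\in M_0$ such that $\varpi^e/\lambda$ is congruent to $1$. For an $M_0$-embedding $\sigma$ of $M$, the unit $(\sigma\varpi/\varpi)^e$ is thus congruent to $1$. Since $e$ is a power of $p$, so is $\sigma\varpi/\varpi$. Choose $\varepsilon>0$ with $v(\sigma\varpi/\varpi-1)\geq\varepsilon$ for all $\sigma$.

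Write $t=\sum_{0\le i<e}a_i\varpi^i$ with $a_i\in M_0$. The nonzero terms have distinct valuations, so $v(\sigma t/t-1)\geq\varepsilon$. Hence $t^e=N_{M/M_0}(t)(1+z)$ with $v(z)\geq\varepsilon$. As $i$ grows, $(1+z)^{p^i}$ tends to $1$, uniformly in $t$. The lemma follows, with $m=ep^i$.
\end{proof}

\begin{prop}\label{wild}
Assume $\ell=p$. Any two splitting fields of degree $p$ over $F$ have the same class.
\end{prop}

\begin{proof}
If such a field exists, all $d_j$ are equal to $p$. By $(*)$, an extension $F(a^{1/p})$ of degree $p$ then splits $X$ if and only if $a\notin K_j^{*p}$ for every $j$. By Kummer theory this excludes only finitely many classes in $F^*/F^{*p}$. By Lemma \ref{units}, infinitely many classes have any given valuation modulo $p\Z_{(p)}$. Inserting a third field if necessary, I am reduced to comparing $F(a^{1/p})$ and $F(c^{1/p})$ when
$$\nu=v(c/a)\notin p\Z_{(p)}.$$

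Using Lemma \ref{units} again, I choose for each $j$ a tower $M_j/K_j$ of Kummer extensions of degree $p$, of total degree $r_j$, in which neither $a$ nor $c$ becomes a $p$-th power. The index of $D_j\otimes M_j$ is $p$. I take $g=x^p-a$. By Lemma \ref{RL}, condition (\ref{goal}) will hold if, for every $j$, the equation
\begin{equation}\label{wildcurve}
x^p=a+c\,t^m
\end{equation}
has no solution in $M_j$ with $t\neq0$. I am free to choose $m$, and to multiply $c$ by a $p$-th power in $F$.

Let $M_{j,0}$ be the maximal unramified subextension of $M_j/F$. Let $W_j$ be the set of numbers $v(\delta)$, where $\delta\in M_{j,0}^*$ is such that $v(\delta)>0$, $v(\delta)\notin p\Z_{(p)}$, and one of $a(1+\delta)$, $c(1+\delta)$ is a $p$-th power in $M_j$. The kernel of $M_{j,0}^*/M_{j,0}^{*p}\to M_j^*/M_j^{*p}$ is finite, so these elements $1+\delta$ lie in finitely many classes. None of these classes is trivial. Hence $v(\delta)\le B$, and in fact $v(\delta)<B$, because $B\in p\Z_{(p)}$. By Lemma \ref{units}(ii), the set $W_j$ is finite. It depends on $c$ only through its class modulo $F^{*p}$.

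Let $W$ be the union of the $W_j$. After multiplying $c$ by a power of $\pi^p$, I may assume that neither $\nu$ nor $-\nu$ belongs to $W$. Choose a power $m'\geq p$ of $p$ such that no element of $W$ is congruent to $\pm\nu$ modulo $m'\Z_{(p)}$. Then choose $m\ge p$ as in Lemma \ref{powers}, for all the $M_j$ at once.

Let $t\in M_j^*$, and write $t^m=s^{m'}(1+\eta)$ as in that lemma. The valuations of $a$ and $cs^{m'}$ differ, since $\nu\notin p\Z_{(p)}$. Hence $a+ct^m$ is not zero, and by Lemma \ref{units}(i) it is congruent to $a+cs^{m'}$ modulo $M_j^{*p}$. Factoring out the dominant term, one finds that it is congruent to $a(1+\delta)$ or to $c(1+\delta)$, where
$$\delta=(cs^{m'}/a)^{\pm1}\in M_{j,0},\qquad v(\delta)>0,\qquad v(\delta)\equiv\pm\nu \pmod{m'\Z_{(p)}}.$$
Now $v(\delta)$ lies neither in $p\Z_{(p)}$ nor in $W$. So $a+ct^m$ is not a $p$-th power in $M_j$, and (\ref{wildcurve}) has no solution.
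\end{proof}

\section{Vanishing of the group of zero-cycles of degree 0}

\begin{thm}\label{main}
Let $k$ be a $p$-adic field, and let $X$ be a projective $k$-variety which is homogeneous under a connected linear algebraic group. Then the degree map $CH_0(X)\to\Z$ is injective.
\end{thm}

\begin{proof}
It is enough to check the hypothesis of Proposition \ref{formal} for every prime $\ell$. Since $F'$ is a field of the same kind as $F$, I write $F$ for $F'$. Let $L$ and $L'$ be two minimal splitting fields, of degree $n>1$.

Suppose $\ell\neq p$. If neither field is totally ramified over $F$, both contain the unramified extension of degree $\ell$. If one of them is totally ramified, they have the same class by Proposition \ref{tame}. In both cases they are linked.

Suppose $\ell=p$. If $n=p$, the two fields are linked by Proposition \ref{wild}. Let $n\geq p^2$, and let $F_1\subset L$ and $F_2\subset L'$ have degree $p$ over $F$. Let $\widetilde K/F$ be a finite Galois extension containing $F_1$, $F_2$ and all the $K_j$. By Lemma \ref{units} there is a tower $M/F$ of Kummer extensions of degree $p$, of total degree $n/p$, which is linearly disjoint from $\widetilde K$.

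I claim that $F_1M$ satisfies $(*)$. Since $L$ does, $d_j\le n$ for every $j$. If $d_j\leq n/p$, the condition for this $j$ already holds for $M$. If $d_j=n$, then $L\otimes_FK_j$ is a field. So $F_1\otimes_FK_j$ is a field, and therefore $F_1M\otimes_FK_j$ is a field of degree $n$ over $K_j$. This proves the claim, and the same holds for $F_2M$.

Thus $L$, $F_1M$, $F_2M$, $L'$ are minimal splitting fields, and each shares an extension of degree $p$ with the next.
\end{proof}

Over a number field there is no analogue of Lemma \ref{RL}. For products of Severi--Brauer varieties it can be replaced by two theorems. The first is due to Kato \cite[Thm.~0.8]{Kato}: if $C$ is a smooth geometrically connected curve over a number field $k$, the map
$$H^3(k(C),\mu_\ell^{\otimes2})\to\prod_vH^3(k_v(C),\mu_\ell^{\otimes2}),$$
where $v$ runs through the places of $k$, is injective. The second is due to Merkurjev and Suslin \cite[Thm.~12.2]{MS}: if $D$ is a central simple algebra of prime index $\ell$ over a field $E$ of characteristic zero, an element $f\in E^*$ is a reduced norm of $D$ if and only if $(D)\cup(f)=0$ in $H^3(E,\mu_\ell^{\otimes2})$.

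\begin{thm}\label{global}
Let $k$ be a number field and $X$ a finite product of Severi--Brauer varieties over $k$. Then the degree map $CH_0(X)\to\Z$ is injective.
\end{thm}

\begin{proof}
Let $D_j$ be the corresponding algebras. I check the hypothesis of Proposition \ref{formal}, again writing $F$ for $F'$. Let $L$ and $L'$ be minimal splitting fields of degree $n>1$. They contain extensions $F(a^{1/\ell})$ and $F(b^{1/\ell})$ of degree $\ell$. After enlarging $k$ inside $F$, I may assume that $F/k$ has degree prime to $\ell$, that $k$ contains $\mu_\ell$, $a$ and $b$, and that the indices of the $D_j$ are powers of $\ell$.

For a place $v$ of $k$, let $n_v$ be the largest of the indices of the $D_j\otimes k_v$. By the theorem of Albert, Brauer, Hasse and Noether, a finite extension of $k$ splits $X$ if and only if its local degrees above each $v$ are divisible by $n_v$. Weak approximation and Krasner's lemma then give $\iota(F)=\max_vn_v$. The same formula, applied over $k(a^{1/\ell})$ and $k(b^{1/\ell})$, shows that $a$ and $b$ are not $\ell$-th powers at any place of
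$$S=\{v : n_v=n\}.$$

Suppose $n\geq\ell^2$. The places of $S$ are finite, so that $k_v^*/k_v^{*\ell}$ has dimension at least $2$ for $v\in S$. Choose $c\in k^*$ whose class at each $v\in S$ is neither a power of that of $a$ nor a power of that of $b$, and which is not an $\ell$-th power at the places with $n_v=n/\ell$. Then $\iota(F(a^{1/\ell},c^{1/\ell}))=n/\ell^2$. So some minimal splitting field over $F$ contains $a^{1/\ell}$ and $c^{1/\ell}$. Another contains $b^{1/\ell}$ and $c^{1/\ell}$. These two fields join $L$ to $L'$.

Suppose $n=\ell$. A group is never the union of two proper subgroups. So one can choose $c\in k^*$ such that the symbols $(a,c)$ and $(b,c)$ of degree $\ell$ are both nonzero in $\br k_v$ for all $v\in S$. Then $k(c^{1/\ell})$ splits $X$. By symmetry it is enough to show that $[k(a^{1/\ell})]=[k(c^{1/\ell})]$ in $CH_0(X)$.

Let $C$ be the smooth projective $k$-curve $x^\ell-a=ct^\ell$. The left-hand side is a norm from $k(C)(a^{1/\ell})$, so $k(C)$ splits $(a,c)$. For $v\in S$ this symbol generates the $\ell$-torsion of $\br k_v$. Hence $k_v(C)$ splits every $D_j$, for every place $v$. This has two consequences. First, the residue field of every closed point of $C$ splits $X$, since it does so everywhere locally. Second, let $E$ be any finite extension of $k(C)$. By Kato's theorem, applied over the field of constants of $E$, and by the theorem of Merkurjev and Suslin, every element of $E^*$ is a reduced norm of $D_j$. It is therefore a norm from a finite extension of $E$ which splits $D_j$.

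Apply this to the $D_j$ in turn. One obtains a finite covering $C'\to C$ of smooth projective connected curves, a morphism $C'\to X$, and a function $f$ on $C'$ whose norm to $C$ is $t$. In $CH_0(X)$ one then has
$$0=\sum_{P'\in C'}{\rm ord}_{P'}(f)\,[k(P')]=\sum_{P\in C}{\rm ord}_P(t)\,[k(P)]=[k(a^{1/\ell})]-[k(c^{1/\ell})].$$
This completes the proof.
\end{proof}

\begin{rmq}
Over a $p$-adic field, a curve all of whose closed points split $X$ need not map to $X$. Let $D$ have index $4$, let $X$ be its variety of right ideals of reduced dimension $2$, and let $C$ be the conic without points. All closed points of $C$ have even degree, so they split $X$. But $D$ and $D^{\otimes3}$ both have index $4$, so $D$ still has index $4$ over $k(C)$, by the index reduction formula \cite{SvdB}. This is why the covering $w^r=\varphi$ appears in Proposition \ref{tame}, and the fields $M_j$ in Proposition \ref{wild}.
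\end{rmq}

\begin{rmq}
Over $\mathbb R$, the group $CH_0(X)$ is generated by $[\mathbb R]$ or by $[\mathbb C]$. Theorem \ref{main} therefore shows that, for any projective homogeneous variety $X$ over a number field $k$, the group $A_0(X_{k_v})$ vanishes at every place $v$. Whether $A_0(X)$ itself always vanishes remains open. The proof of Theorem \ref{global} suggests looking for a local-global principle for norms from splitting fields of $X$ over function fields of curves.
\end{rmq}

\end{document}
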